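\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\proof}{\noindent {\it Proof.\/}\ }
\newcommand{\qed}{{\it Q.E.D.\/} \bigskip\par}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BZ}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathop{\mathrm{dist}}}
\newcommand{\diag}{\mathop{\mathrm{diag}}}
\numberwithin{equation}{section}
\begin{document}

\title{Periodic Schr\"odinger Operators \\ and \\ Singularities of Spectral Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the singularities that a band function of a periodic
operator $-\Delta+V$ in the plane can have at a simple edge of a
spectral gap. Up to an analytic change of coordinates and a constant
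factor, they are exactly the analytic germs with an extremum and a
finite Milnor number. In particular, gap edges can be degenerate to
any finite order without a magnetic field. The same germs occur in
every dimension $d\ge2$, at any prescribed quasi-momentum, and $V$ can
be taken to be a trigonometric polynomial. This follows from a more
general statement: up to a positive factor, every real even
trigonometric polynomial is approximated by an isolated band function,
with exact agreement of finitely many Taylor coefficients. As an
application, the integrated density of states of smooth periodic
potentials has no universal H\"older exponent when $d\ge2$.
\end{abstract}

\section{Introduction}

In 1987, Kirsch and Simon \cite{KS} proved that the bottom of the
spectrum of a periodic Schr\"odinger operator is always
non-degenerate. This paper is concerned with the other edges of the
spectrum.

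Let $\Gamma\subset\R^d$ be a lattice, and let $\Gamma^*$ be the lattice
of vectors $m$ with $m\cdot\Gamma\subset2\pi\mathbb Z$. Put
$X=\R^d/\Gamma$ and $\BZ=\R^d/\Gamma^*$. For a real bounded
$\Gamma$-periodic function $V$ and for $\theta\in\BZ$, let $H(\theta)$
be the operator $-\Delta+V$ on functions that satisfy
\begin{equation}\label{eq:qp}
 u(x+\gamma)=e^{i\theta\cdot\gamma}u(x)\qquad(\gamma\in\Gamma).
\end{equation}
Its eigenvalues $\lambda_1(\theta)\le\lambda_2(\theta)\le\cdots$ are
the band functions. They are even in $\theta$, and the union of their
ranges is the spectrum of $-\Delta+V$ on $\R^d$. Suppose that
$E=\lambda_n(\theta_0)$ is an endpoint of a gap and a simple eigenvalue
of $H(\theta_0)$. Then $\lambda_n$ is analytic near $\theta_0$ and has
an extremum there. The edge is called degenerate if the Hessian of
$\lambda_n$ at $\theta_0$ is singular, that is, if the effective mass
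is infinite in some direction.

The germ of $\lambda_n$ at $\theta_0$ controls much of the analysis
near $E$. It enters the Liouville theorems of Kuchment and Pinchover
\cite{KP}, and the internal Lifshitz tails studied by Klopp \cite{Kl}.
Klopp and Wolff \cite{KW} worked out these tails in the plane without
assuming that the edge is non-degenerate. One would therefore like to
know which germs actually occur.

For $d=1$ all edges are non-degenerate. For $d\ge2$ most of the
literature aims at restricting them. It has long been conjectured that
the edges of a generic potential are non-degenerate; see
\cite{CdV91,Ku}. Klopp and Ralston \cite{KR} showed that they are
generically simple. In the plane, Filonov and Kachkovskiy \cite{FK}
proved that the extrema of band functions are isolated, and Parnovski
and Shterenberg \cite{PS} removed any degeneracy by a small
perturbation with a larger period.

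Less is known in the opposite direction. Shterenberg \cite{Sh}
constructed a degenerate lower edge, with a magnetic field. Harrison,
Kuchment, Sobolev and Winn \cite{HKSW} found edges that are attained
inside the reduced Brillouin zone, by passing from graphs to
differential operators. We know of no earlier example of a degenerate
edge for $-\Delta+V$.

Our goal is a complete answer for simple edges in the plane. Call two
real analytic germs $f,g$ at $0\in\R^d$ {\it equivalent\/} if
$g=c\,f\circ\phi$ for a constant $c>0$ and a local analytic
diffeomorphism $\phi$ that fixes $0$. The Milnor number of $f$ is
\[
 \mu(f)=\dim\,\C\{\xi\}/(\partial_1f,\dots,\partial_df).
\]
It is finite if and only if $f$ has no complex critical points in a
punctured neighbourhood of $0$.

\begin{theorem}\label{th:class}
Let $d=2$. Fix $\Gamma$ and $\theta_0\in\BZ$, and let $f$ be a real
analytic germ at $0$ with $f(0)=0$. If $\theta_0=-\theta_0$ in $\BZ$,
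assume that $f$ is even. The following are equivalent.
\begin{enumerate}
\item[(a)] There are a real bounded $\Gamma$-periodic potential, a
bounded gap $(E',E)$ of its spectrum and an index $n$ such that
$E=\lambda_n(\theta_0)$ is a simple eigenvalue of $H(\theta_0)$ and the
germ $\lambda_n(\theta_0+\xi)-E$ is equivalent to $f$.
\item[(b)] $f\ge0$ near $0$, and $\mu(f)<\infty$.
\end{enumerate}
The implication (b) $\Rightarrow$ (a) holds for every $d\ge2$. The
potential can be chosen to be a trigonometric polynomial for which $E$
is attained only by $\lambda_n$, and only at $\pm\theta_0$.
\end{theorem}

The evenness assumption is harmless, since every band function is even
about such a point $\theta_0$. Lower endpoints of gaps are described in
the same way, with $f\le0$. Thus $\xi_1^2+\xi_2^4$ and
$\xi_1^{100}+\xi_2^{100}$ are edge germs in the plane, whereas
$(\xi_1^2+\xi_2^2)^2$ is not.

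The existence part comes from the following theorem. A trigonometric
polynomial on $\BZ$ is a finite linear combination of the functions
$e^{i\theta\cdot\gamma}$, $\gamma\in\Gamma$.

\begin{theorem}\label{th:jets}
Let $d\ge2$. Let $p$ be a real even trigonometric polynomial on $\BZ$,
let $S\subset\BZ$ be finite, and let $N\ge0$ and $\delta>0$. There are
a real $\Gamma$-periodic trigonometric polynomial $V$, an index $n\ge2$
and a number $\eps>0$ such that
\begin{enumerate}
\item[(i)] $\max\lambda_{n-1}<\min\lambda_n$ and
$\max\lambda_n<\min\lambda_{n+1}$;
\item[(ii)] $\|\eps^{-1}\lambda_n-p\|_{C^{N+1}(\BZ)}<\delta$;
\item[(iii)] $\eps^{-1}\lambda_n$ and $p$ have the same derivatives of
order $\le N$ at every point of $S$.
\end{enumerate}
\end{theorem}

The proof adapts the method by which Colin de Verdi\`ere \cite{CdV87}
prescribed finitely many eigenvalues. One solves the problem on a
graph, approximates the graph by a differential operator, and removes
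the error by a topological argument. The graph of a general $p$ is not
planar, however, and its weights have both signs, while tunnelling in a
scalar potential gives weights of one sign only. We overcome both
obstacles by inserting auxiliary vertices. Some of them create bands
{\it below\/} the one that we are constructing, which is why there is
no conflict with \cite{KS}. The two local moves that we use are
one-particle versions of the subdivision and crossing gadgets of
Oliveira and Terhal \cite{OT}. The passage to a differential operator
is a high contrast limit, of the kind studied by Hempel and Lienau
\cite{HL}.

Section 2 treats the discrete problem, which is the model for the rest.
In Section 3 we build the potential and prove Theorem \ref{th:jets}.
Section 4 contains the proof of Theorem \ref{th:class}, and Section 5
some final comments. A lemma from perturbation theory is proved in the
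Appendix.

\section{Band Functions of Periodic Graphs --- a Prototype}

\subsection{Periodic matrices}

Consider a graph on which $\Gamma$ acts freely, with finitely many
orbits of vertices and edges. Multiple edges are allowed, but the two
ends of an edge are distinct. A {\it periodic matrix\/} $A$ is given by
a real diagonal entry at each vertex and a real weight on each edge,
all invariant under $\Gamma$. Its off-diagonal entry at a pair of
vertices is the sum of the weights of the edges that join them.

Let $\ell$ be the number of vertex orbits. On functions that satisfy
(\ref{eq:qp}), $A$ acts by a Hermitian $\ell\times\ell$ matrix
$A(\theta)$, whose entries are trigonometric polynomials. We call the
graph {\it embedded\/} if its vertices are distinct points of $\R^d$,
permuted by the translations in $\Gamma$, and its edges are straight
segments that meet each other and the vertices only at their endpoints.

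Throughout Sections 2 and 3, $t$ runs over a closed ball $K$ in a
finite dimensional space, and
\begin{equation}\label{eq:pt}
 p_t(\theta)=c_0(t)+2\sum_{\gamma\in F}c_\gamma(t)\cos(\theta\cdot\gamma).
\end{equation}
Here $F\subset\Gamma\setminus\{0\}$ is finite, and the coefficients are
real and continuous in $t$.

\subsection{Removing crossings and signs}

\begin{proposition}\label{pr:graph}
There are an embedded graph and periodic matrices $A_t$ on it,
continuous in $t$, with the following properties. Every edge has weight
$-1$. In the block decomposition
\[
 A_t(\theta)=\begin{pmatrix}a&b^*\\ b&D\end{pmatrix}
\]
that singles out the first vertex orbit, $D$ is invertible and has at
least one negative eigenvalue for all $(t,\theta)$, and
\begin{equation}\label{eq:schur}
 a-b^*D^{-1}b=p_t(\theta).
\end{equation}
\end{proposition}

\proof
We start from the graph with vertex set $\Gamma$ and diagonal entry
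$c_0(t)$. For each $\gamma\in F$ we join $x$ to $x+\gamma$ by two edges,
of weights $c_\gamma(t)+R_0$ and $-R_0$. The constant $R_0>0$ is so
large that no weight vanishes for $t\in K$. The $1\times1$ matrix of
this graph is $p_t(\theta)$.

Draw the edges as polygonal paths, periodically and in general
position. If $d\ge3$ they have no crossings. If $d=2$ they have
finitely many crossings in $X$, each a transversal double point away
from the corners and the vertices.

We modify the graph by two moves, always performed on a whole
$\Gamma$-orbit.
\begin{enumerate}
\item {\it Subdivision.} Put a new vertex on an edge of weight
$w\ne0$. Give the two halves the weight $-1$ and the new vertex the
diagonal entry $-1/w$. Subtract $w$ from the diagonal entries at the
two old ends.
\item {\it Crossing.} Suppose that two straight edges of weight $-1$
are the diagonals of a small quadrilateral, which contains no other
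part of the graph. Put a new vertex with diagonal entry $1$ at the
crossing, and give the four half-diagonals the weight $-1$. Add the
four sides as edges of weight $+1$. Add $1$ to the diagonal entries at
the four corners.
\end{enumerate}
Each move adds one vertex orbit, with no edges inside it and with a
diagonal entry $\alpha\ne0$. Eliminating this orbit, that is, taking
the Schur complement, adds $-1/\alpha$ to the entry $(i,j)$ for every
pair of neighbours $i,j$ of a new vertex, including $i=j$. In the first
move $-1/\alpha=w$. In the second $-1/\alpha=-1$, which restores the
two diagonals and cancels the four sides. In both cases the elimination
gives back exactly the matrix that we had before the move.

Now subdivide every edge at least once, and at each corner of its path.
Subdivide also just before and after every crossing, on both strands.
All edges are then straight and of weight $-1$. Apply the second move
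to every crossing, and subdivide the new edges of weight $+1$. Finally,
add an orbit of isolated vertices with diagonal entry $-1$. The
resulting graph is embedded, and all its weights are $-1$.

Eliminating the added orbits in reverse order is Gaussian elimination
with the non-zero pivots $\alpha$, and it ends with $p_t(\theta)$.
Hence $D$ is congruent to the diagonal matrix of the pivots, one of
which is $-1$, and (\ref{eq:schur}) holds.
\qed

\subsection{Isolating the band}

Formula (\ref{eq:schur}) only says that $p_t$ is a Schur complement. To
turn it into an eigenvalue, we send the auxiliary eigenvalues to
$\pm\infty$. For $s>0$ put
\[
 A^s_t(\theta)=\begin{pmatrix}a&s\,b^*\\ s\,b&s^2D\end{pmatrix}.
\]
This is a periodic matrix on the same graph. Its edge weights are
negative and independent of $t$. Let $\mu_1\le\dots\le\mu_\ell$ be its
eigenvalues, and fix $R>3+\max|p_t|$.

\begin{proposition}\label{pr:isolate}
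There is an index $n\ge2$ such that, for all large $s$ and all
$(t,\theta)$,
\begin{equation}\label{eq:gap}
 \mu_j<-R\ \ (j<n),\qquad |\mu_n|<R-2,\qquad \mu_j>R\ \ (j>n).
\end{equation}
As $s\to\infty$, $\mu_n\to p_t$ in $C^\infty(\BZ)$, uniformly in $t$.
\end{proposition}

\proof
For $|z|\le R$ and large $s$, the block $s^2D-z$ is invertible and has
the same number $n-1\ge1$ of negative eigenvalues as $D$. This number
is constant, because $K\times\BZ$ is connected. The Schur complement of
this block in $A^s_t-z$ is
\begin{equation}\label{eq:feshbach}
 a-z-b^*(D-s^{-2}z)^{-1}b=p_t(\theta)-z+O(s^{-2}).
\end{equation}
The error estimate holds with all derivatives in $(z,\theta)$,
uniformly in $t$. Thus (\ref{eq:feshbach}) is positive at $z=-R$ and
negative at $z=R$. By additivity of inertia, $A^s_t$ has $n-1$
eigenvalues below $-R$ and exactly one in $[-R,R]$. The latter is the
zero of (\ref{eq:feshbach}), and the implicit function theorem gives
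its convergence.
\qed

\section{Schr\"odinger Operators Based on Graphs}

In this section $s$ is fixed and (\ref{eq:gap}) holds. We write $-c_e$
for the weight of the edge $e$ in $A^s_t$, so that $c_e>0$. Its
quadratic form is
\begin{equation}\label{eq:graphform}
 \langle A^s_t(\theta)u,u\rangle
 =\sum_e c_e\,|u(e_+)-u(e_-)|^2+\sum_i w_i(t)\,|u(i)|^2 .
\end{equation}
The sums run over the orbits of edges and vertices, $e_\pm$ are the
ends of $e$, and the real numbers $w_i(t)$ are continuous in $t$. The
letter $C$ denotes constants independent of $\eps$, $t$ and real
$\theta$.

\subsection{Construction of the potential}

Surround the vertices by disjoint closed balls $B_i$ of a small common
radius, and let $\beta$ be the volume of one ball. Let $T_e$ be a thin
closed round tube about the part of $e$ outside the balls, with its two
ends on the spheres $\partial B_{e_\pm}$. We take the tubes so thin
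that they are disjoint and meet no other balls. Let $B$ and $T$ be the
unions of the balls and of the tubes. Define
\[
 \kappa_e=\min\Bigl\{\int_{T_e}|\nabla h|^2:\ h\in H^1(T_e),\
 h=0\text{ on one end},\ h=1\text{ on the other}\Bigr\}>0 .
\]

For $0<\eps<1$, let $L_\eps$ be the $\rho$-neighbourhood of
$\partial B\cup\partial T$. By the Sobolev and H\"older inequalities we
can choose $\rho=\rho(\eps)\le\eps$ so small that
\begin{equation}\label{eq:layer}
 \int_{L_\eps}|v|^2\le\eps^2\|v\|^2_{H^1(X)}\qquad(v\in H^1(X)).
\end{equation}
Here and below, integrals are taken over one period. Choose smooth
functions $\varphi$ and $\varphi_e$ with values in $[0,1]$, compatible
with the translations in $\Gamma$. They are to be equal to $1$ on $B$
and on $T_e$ respectively, and supported in the $\rho$-neighbourhoods
of these sets. Put
\begin{equation}\label{eq:sigma}
 \sigma=\varphi+\eps\sum_e\frac{\beta c_e}{\kappa_e}\,\varphi_e+\eps^2 ,
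\end{equation}
where the sum is over all edges. Let $W_t$ be a smooth periodic
function that is equal to $w_i(t)$ on $B_i$ and depends linearly on the
numbers $w_i(t)$. Our potential is
\begin{equation}\label{eq:potential}
 V_{\eps,t}=\frac{\Delta\sqrt\sigma}{\sqrt\sigma}+\eps W_t .
\end{equation}

Substitute $u=\sqrt\sigma\,v$ in the quadratic form of $H(\theta)$. We
find that the numbers $\lambda_j(\theta)/\eps$ are the eigenvalues of
the form $q$ relative to the form $M$, on functions $v$ that satisfy
(\ref{eq:qp}), where
\begin{equation}\label{eq:forms}
 q(v)=\mathcal D(v)+\int\sigma W_t|v|^2,\quad
 \mathcal D(v)=\frac1\eps\int\sigma|\nabla v|^2,\quad
 M(v)=\int\sigma|v|^2 .
\end{equation}
Note that $|q-\mathcal D|\le CM$.

\subsection{Convergence of band functions}

\begin{lemma}\label{le:mass}
For all $v\in H^1_{\rm loc}$ that satisfy (\ref{eq:qp}),
\begin{equation}\label{eq:mass}
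 \int_{X\setminus B}\sigma|v|^2\le C\eps\,\bigl(\mathcal D(v)+M(v)\bigr).
\end{equation}
\end{lemma}

\proof
Replacing $v$ by $|v|$, we may assume that $v$ is periodic. We have
$\sigma\ge1$ on $B$, $\sigma\ge\eps/C$ on $T$, and $\sigma\ge\eps^2$
everywhere. The Poincar\'e inequality on $X$, and on the union of a
tube and an adjacent ball, therefore gives
\[
 \|v\|^2_{H^1(X)}\le C\eps^{-1}(\mathcal D+M),\qquad
 \int_T|v|^2\le C(\mathcal D+M).
\]
Split $X\setminus B$ into three parts. On $L_\eps$ use $\sigma\le C$
and (\ref{eq:layer}). On $T\setminus L_\eps$ use $\sigma\le C\eps$. On
the remaining part $\sigma=\eps^2$. Each part contributes at most
$C\eps(\mathcal D+M)$.
\qed

\begin{proposition}\label{pr:C0}
As $\eps\to0$, uniformly in $(t,\theta)$, we have
$\lambda_j/\eps\to\mu_j$ for $j\le\ell$ and
$\lambda_{\ell+1}/\eps\to+\infty$.
\end{proposition}

\proof
By compactness it is enough to consider a sequence along which
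$\eps\to0$ and $(t,\theta)$ converges.

{\it Upper bound.} Let $\eta>0$. Each tube is bi-Lipschitz to a
cylinder. Hence the minimum $\kappa_e$ is approached within $\eta$ by a
Lipschitz function that is constant near both ends. We can thus choose
compactly supported Lipschitz functions $h_i$, one for each vertex and
permuted by $\Gamma$, with the following properties:
\begin{itemize}
\item $h_i=1$ near $B_i$ and $h_i=0$ near the other balls;
\item on $T_e$ we have $h_{e_+}+h_{e_-}=1$, and the other $h_i$ vanish;
\item $\int_{T_e}|\nabla h_{e_+}|^2\le\kappa_e+\eta$.
\end{itemize}
For a function $u$ on the vertices that satisfies (\ref{eq:qp}), put
$v=\sum_iu(i)h_i$. If $\eps$ is small, $\nabla v$ vanishes on the
support of $\varphi$. By (\ref{eq:graphform}) and (\ref{eq:sigma}),
\[
 M(v)=(\beta+o(1))|u|^2,\qquad
 q(v)\le\beta\langle A^s_t(\theta)u,u\rangle+(C\eta+o(1))|u|^2 .
\]
The min-max principle gives $\limsup(\lambda_j/\eps-\mu_j)\le0$ for
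$j\le\ell$.

{\it Lower bound.} Suppose that $\lambda_j/\eps$ is bounded along a
subsequence. Take $M$-orthonormal eigenfunctions $v_1,\dots,v_j$ for
the first $j$ eigenvalues. Their values of $\mathcal D$ are bounded. By
the proof of Lemma \ref{le:mass}, they are bounded in $H^1$ on the
interior of $B\cup T$, over one period. Moreover
$\int_B|\nabla v_i|^2\le\eps\mathcal D(v_i)\to0$.

Passing to a subsequence, we may assume that they converge weakly in
this $H^1$ space and strongly in $L^2(B)$. The limits are constant on
each ball, so they define functions $u_1,\dots,u_j$ on the vertices.
By (\ref{eq:mass}), the vectors $\sqrt\beta\,u_i$ are orthonormal. In
particular $j\le\ell$, which proves the claim about $\lambda_{\ell+1}$.

Let $v$ be a linear combination of the $v_i$ with fixed coefficients,
and let $u$ be the same combination of the $u_i$. Weak lower
semicontinuity on the tubes and the definition of $\kappa_e$ give
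\[
 \liminf\mathcal D(v)\ge\beta\sum_ec_e|u(e_+)-u(e_-)|^2 .
\]
By (\ref{eq:mass}), $\int\sigma W_t|v|^2$ tends to
$\beta\sum_iw_i|u(i)|^2$. Since $q(v)\le(\lambda_j/\eps)M(v)$, the
Rayleigh quotient of the limit matrix is at most
$\liminf\lambda_j/\eps$ on a space of dimension $j$. Thus
$\liminf(\lambda_j/\eps-\mu_j)\ge0$.
\qed

We also need the derivatives in $\theta$. They are controlled by the
following form of analytic perturbation theory, which is proved in the
Appendix.

\begin{lemma}\label{le:kato}
Let $q$ be a closed symmetric form with compact resolvent, such that
$q(v)\ge-C\|v\|^2$. Let $q_\zeta$, $\zeta\in\C^d$, be forms on the same
domain, polynomial in $\zeta$, such that
\begin{equation}\label{eq:relative}
 |q_\zeta(v)-q(v)|\le C|\zeta|\bigl(q(v)+(C+1)\|v\|^2\bigr)
 \qquad(|\zeta|\le1).
\end{equation}
Suppose that $q$ has a simple eigenvalue $\lambda$, with
$|\lambda|\le C$, at distance at least $1$ from the rest of its
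spectrum. Then there is $r>0$, depending only on $C$, such that for
$|\zeta|<r$ the form $q_\zeta$ has exactly one eigenvalue in the disc
$|z-\lambda|<1/2$. This eigenvalue is holomorphic in $\zeta$.
\end{lemma}

\begin{proposition}\label{pr:CN}
For every $N\ge0$ and $\eta>0$ there are $n\ge2$, $\eps>0$ and real
$\Gamma$-periodic trigonometric polynomials $V_t$, continuous in $t$ in
the supremum norm, with the following property. For every $t\in K$,
condition (i) of Theorem \ref{th:jets} holds and
\[
 \|\eps^{-1}\lambda_n-p_t\|_{C^{N+1}(\BZ)}<\eta .
\]
\end{proposition}

\proof
By Proposition \ref{pr:isolate}, choose $s$ so that $\mu_n$ is within
$\eta/3$ of $p_t$ in $C^{N+1}$. Consider the potentials
(\ref{eq:potential}). By (\ref{eq:gap}) and Proposition \ref{pr:C0},
for small $\eps$ the range of $\lambda_n/\eps$ is bounded, and its
distance from the ranges of all other $\lambda_j/\eps$ exceeds $3/2$.

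Fix a smooth map $\chi:\R^d\to\R^d$ that is constant on every ball and
satisfies $\chi(x+\gamma)=\chi(x)+\gamma$. For real $\zeta$,
multiplication by $e^{i\zeta\cdot\chi}$ maps functions with
quasi-momentum $\theta$ to functions with quasi-momentum
$\theta+\zeta$, and it preserves $M$. It transforms $q$ into
\[
 q_\zeta(v)=\frac1\eps\int\sigma\,
 \bigl(\nabla v+iv\nabla(\zeta\cdot\chi)\bigr)\cdot
 \bigl(\nabla\bar v-i\bar v\nabla(\zeta\cdot\chi)\bigr)
 +\int\sigma W_t|v|^2 .
\]
We use this formula to define $q_\zeta$ for complex $\zeta$. Since
$\nabla\chi=0$ on $B$, Lemma \ref{le:mass} gives
\[
 \frac1\eps\int\sigma|\nabla\chi|^2|v|^2\le C(\mathcal D+M).
\]
By the Cauchy--Schwarz inequality, (\ref{eq:relative}) holds with
$\|v\|^2=M(v)$ and with a constant independent of $\eps$, $t$ and
$\theta$. Lemma \ref{le:kato} and Cauchy's estimates now bound each
derivative of $\lambda_n/\eps$ uniformly. The uniform convergence
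$\lambda_n/\eps\to\mu_n$ is therefore convergence in $C^{N+1}$. Fix
$\eps$ so that the difference is less than $\eta/3$ for all $t$.

Finally, replace $V_{\eps,t}$ by its Fej\'er means. These converge to
$V_{\eps,t}$ uniformly in $(t,x)$, so the band functions converge
uniformly. Apply Lemma \ref{le:kato} to the operators
$\eps^{-1}((-i\nabla+\theta+\zeta)^2+V)$ on $X$, with $\eps$ now fixed.
As before, it turns this into convergence of the $n$th band function in
$C^{N+1}$. A Fej\'er mean of sufficiently high order, the same for all
$t$, is the required $V_t$.
\qed

\subsection{Proof of Theorem \ref{th:jets}}

We may assume that $S$ is not empty. For a smooth real even function
$g$ on $\BZ$, let $Jg$ be the list of its derivatives of order $\le N$
at the points of $S$. Let $\mathcal J$ be the range of $J$, a finite
dimensional space. Even trigonometric polynomials are dense among even
functions in the $C^N$ norm, so $J$ maps them onto $\mathcal J$. Choose
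a linear map $t\mapsto r_t$ from $\mathcal J$ to real even trigonometric
polynomials, with $Jr_t=t$.

Let $K\subset\mathcal J$ be a closed ball about $0$ on which
$\|r_t\|_{C^{N+1}}<\delta/2$. Put $p_t=p+r_t$. This family has the form
(\ref{eq:pt}). Choose $\eta<\delta/2$ so small that $Jg\in K$ for every
even $g$ with $\|g\|_{C^{N+1}}<\eta$. Apply Proposition \ref{pr:CN},
and put $f_t=\lambda_n/\eps$.

The function $f_t$ is even, because $V_t$ is real. It depends
continuously on $t$ in $C^{N+1}$, again by Lemma \ref{le:kato}. Hence
\[
 t\longmapsto J(p_t-f_t)=t+Jp-Jf_t
\]
is a continuous map of $K$ into itself. By Brouwer's theorem it has a
fixed point. At that point $Jf_t=Jp$, which is (iii). Properties (i)
and (ii) hold for every $t\in K$.
\qed

\section{Singularities of Spectral Edges}

\subsection{Realization of a given germ}

Theorem \ref{th:jets} prescribes Taylor coefficients. We must still
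make sure that the points of $S$ are global minima of the band
function.

\begin{proposition}\label{pr:edge}
Let $d\ge2$, and let $p\ge0$ be an even trigonometric polynomial on
$\BZ$ whose zero set $S$ is finite and non-empty. For all large $N$,
the potential in Theorem \ref{th:jets} can be chosen so that
\[
 \tfrac12\,p\le\eps^{-1}\lambda_n\le2p\qquad\text{on }\BZ .
\]
Then $0$ is the upper endpoint of a bounded gap. It is attained only by
$\lambda_n$, and exactly on $S$.
\end{proposition}

\proof
By the {\L}ojasiewicz inequality, $p\ge c\dist(\theta,S)^{N+1}$ for all
large $N$, with $c=c(N)>0$. By (ii), (iii) and Taylor's formula,
\[
 |\eps^{-1}\lambda_n-p|\le C_N\,\delta\dist(\theta,S)^{N+1}.
\]
Take $\delta<c/(2C_N)$. The last assertions follow from (i) and
$n\ge2$.
\qed

\noindent{\it Proof of (b) $\Rightarrow$ (a) in Theorem \ref{th:class},
for $d\ge2$.}\
Since $f\ge0$, every real zero of $f$ is a critical point. Hence $0$ is
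an isolated real zero, and $f(\xi)\ge c|\xi|^k$ near $0$ for some $c>0$
and some integer $k$. Take $N_0\ge\max(k,\mu(f)+1)$.

There is a smooth even function on $\BZ$ that is equal to
$f(\theta-\theta_0)$ near $\theta_0$. (The evenness of $f$ is used here
when $\theta_0=-\theta_0$.) As in Section 3.3, there is then a real
even trigonometric polynomial $p_0$ with the same derivatives of order
$\le N_0$ at $\theta_0$. It is positive in a punctured neighbourhood of
$\{\pm\theta_0\}$. Let $\gamma_1,\dots,\gamma_d$ be a basis of
$\Gamma$, and put
\[
 h(\theta)=\sum_{j=1}^d(1-\cos(\theta\cdot\gamma_j)),\qquad
 p=p_0+\Lambda\bigl(h(\theta-\theta_0)\,h(\theta+\theta_0)\bigr)^{N_0}.
\]
For large $\Lambda$, the even trigonometric polynomial $p$ is
non-negative and vanishes only at $\pm\theta_0$. Its derivatives of
order $\le N_0$ at $\theta_0$ are those of $p_0$.

Apply Proposition \ref{pr:edge} with $N\ge N_0$. The germs
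$\eps^{-1}\lambda_n(\theta_0+\xi)$ and $f(\xi)$ have the same Taylor
polynomial of degree $\mu(f)+1$. We now use Tougeron's finite
determinacy theorem \cite[\S6]{AGV}. It states that if a real or
complex analytic germ $f$ has a critical point with $\mu(f)<\infty$,
then every analytic germ with the same Taylor polynomial of degree
$\mu(f)+1$ is of the form $f\circ\phi$, for a local analytic
diffeomorphism $\phi$. This proves (a), with $E=0$.
\qed

For a lower endpoint of a gap, apply Theorem \ref{th:jets} to $-p$.
Here is a consequence for the integrated density of states
$\mathcal N$.

\begin{corollary}
For every $d\ge2$ and every integer $k\ge1$ there is a real
trigonometric polynomial $V$ such that
\[
 C^{-1}E^{d/2k}\le\mathcal N(E)-\mathcal N(0)\le CE^{d/2k}
\]
for all small $E>0$. Thus no H\"older exponent is valid for the
integrated densities of states of all smooth periodic potentials.
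\end{corollary}

\proof
Apply Proposition \ref{pr:edge} to $p=h^k$. For small $E>0$, the
difference $\mathcal N(E)-\mathcal N(0)$ is a constant multiple of the
volume of the set $\{\theta:\lambda_n(\theta)\le E\}$. On $\BZ$, the
function $\lambda_n$ is comparable to $\dist(\theta,0)^{2k}$.
\qed

\subsection{The restriction in dimension two}

It remains to show that the Milnor number is always finite in the
plane. The reason is that the complex Fermi curve has no multiple
components. This comes from its behaviour at infinity, which is well
understood from the work of Krichever \cite{Kr} and of Kn\"orrer and
Trubowitz \cite{KT}. We include a short version of their type of
argument, valid for bounded potentials.

\begin{proposition}\label{pr:reduced}
Let $d=2$, let $V$ be real, bounded and periodic, and let
$E=\lambda_n(\theta_0)$ be a simple eigenvalue of $H(\theta_0)$. Then
the germ $\lambda_n(\theta_0+\xi)-E$ has finite Milnor number.
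\end{proposition}

\proof
We may take $E=0$. Realize $H(\theta)$ as $(-i\nabla+\theta)^2+V$ on
$X$, for $\theta\in\C^2$. The operator $H(\theta)(1-\Delta)^{-1}-I$
belongs to the Schatten class of order $3$. Hence the regularized
determinant
\[
 \Phi(\theta)={\det}_3\bigl(H(\theta)(1-\Delta)^{-1}\bigr)
\]
is an entire function, and it vanishes exactly where $H(\theta)$ is not
invertible. Regularized determinants are multiplicative up to
exponential factors; see \cite[Chapter 9]{Si}. This has two
consequences.

First, the divisor of $\Phi$ is invariant under $\Gamma^*$, since
$H(\theta+m)$ is conjugate to $H(\theta)$ by $e^{im\cdot x}$. Second,
near $\theta_0$ the function $\Phi$ is $\lambda_n$ times a non-vanishing
holomorphic function. Indeed, if $\Pi(\theta)$ is the Riesz projection
of $\lambda_n(\theta)$, then $H+\Pi$ is invertible and
\[
 H=\bigl(I-(1+\lambda_n)^{-1}\Pi\bigr)(H+\Pi).
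\]

Identify $\Gamma^*$ with a lattice in $\C$, and use the coordinates
$a=\theta_1+i\theta_2$ and $b=\theta_1-i\theta_2$. The eigenvalues of
$(-i\nabla+\theta)^2$ are $(a+m)(b+\bar m)$, $m\in\Gamma^*$, and its
eigenfunctions are orthogonal. Put $y=|a-\bar b|=2|\mathrm{Im}\,\theta|$.
For each $m$, one of $|a+m|$ and $|b+\bar m|$ is at least $y/2$.

Fix $\tau>0$ less than half the length of a shortest non-zero vector of
$\Gamma^*$. Suppose that
\begin{equation}\label{eq:far}
 \dist(a,\Gamma^*)\ge\tau,\qquad\dist(\bar b,\Gamma^*)\ge\tau,\qquad
 y>2\|V\|_\infty/\tau .
\end{equation}
Then all these eigenvalues have modulus at least $\tau y/2>\|V\|_\infty$.
So $H(\theta)$ is invertible, and it remains so if $V$ is replaced by
$sV$ with $0\le s\le1$. In particular $\Phi\not\equiv0$.

Let $Z$ be the union of the components of the divisor of $\Phi$ that
have multiplicity at least two, and suppose that $Z$ is not empty. It
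descends to a closed analytic curve in $\C^2/\Gamma^*\cong(\C^*)^2$.
Such a curve cannot be compact, so $y$ is unbounded on $Z$. Take a
point of $Z$ with $y$ very large.

If both distances in (\ref{eq:far}) are less than $\tau$, the point
lies in a bidisc $|a+m|<\tau$, $|b+\bar m'|<\tau$, with
$m,m'\in\Gamma^*$. A bidisc contains no compact analytic curve, so $Z$
meets its boundary. We can therefore move to a point of $Z$ at which
one of the two distances is at least $\tau$, changing $y$ by at most
$4\tau$. The other distance is then less than $\tau$, because
$H(\theta)$ is not invertible. The two cases are symmetric. After a
translation by $\Gamma^*$, we may assume that our point $(a_0,b_0)$
satisfies
\[
 |a_0|<\tau,\qquad\dist(\bar b_0,\Gamma^*)\ge\tau .
\]

Keep $b=b_0$ fixed. On the circle $|a|=\tau$, condition (\ref{eq:far})
holds. Hence the number of zeros of $\Phi$ in $|a|<\tau$ does not change
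along the homotopy $sV$. For $s=0$ there is exactly one zero, a simple
one at $a=0$. For $s=1$, the point $a_0$ is a zero of order at least
two. This is a contradiction, so $Z$ is empty.

It follows that the germ of $\lambda_n$ at $\theta_0$ is non-zero and
has no repeated factor. A reduced plane curve has isolated
singularities, and all critical points of $\lambda_n$ near $\theta_0$
lie on the curve $\lambda_n=0$. Therefore $\lambda_n$ has no complex
critical point near $\theta_0$, except possibly $\theta_0$ itself.
\qed

\noindent{\it Proof of (a) $\Rightarrow$ (b) in Theorem
\ref{th:class}.}\
Since $(E',E)$ is a gap and $\lambda_n$ is continuous, $\lambda_n\ge E$
near $\theta_0$. Proposition \ref{pr:reduced} gives the finiteness of
the Milnor number. Both properties are preserved by equivalence.
\qed

\section{Conclusion}

At a simple edge in the plane, a band function is subject to no local
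restriction other than time reversal symmetry and the finiteness of its
Milnor number. The non-degeneracy of the bottom of the spectrum has no
counterpart for gaps in general. Any theorem on the non-degeneracy of
all gap edges in dimension $d\ge2$ must exclude some trigonometric
polynomials. Our examples are obtained by tuning finitely many
parameters, so they do not bear on the conjecture about generic
potentials.

The constant factor in our notion of equivalence only reflects the
choice of the period. If the lattice may be dilated, the factor can be
made equal to $1$, since a dilation rescales the energy and changes
$\theta$ linearly.

We have not classified the edges at which several bands meet. Nor do
we know whether the Milnor number must be finite for $d\ge3$. Theorem
\ref{th:jets} produces band functions that are constant to any
prescribed finite order along a curve through a given point, but it
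does not produce an extremum along a whole curve. Finally, the index
$n$ in our construction grows with the complexity of the germ. It
would be interesting to find the least index at which a given
singularity can appear.

\appendix

\section{Proof of Lemma \ref{le:kato}}

The argument is the usual one for holomorphic families of sectorial
forms \cite[Chapter VII, \S4]{Ka}. We repeat it to keep track of the
constants.

Let $H$ be the self-adjoint operator of $q$, and put $G=H+C+1\ge1$. By
(\ref{eq:relative}) and polarization,
\[
 q_\zeta(v)-q(v)=\langle P(\zeta)G^{1/2}v,G^{1/2}v\rangle,\qquad
 \|P(\zeta)\|\le2C|\zeta| ,
\]
where $P(\zeta)$ is a polynomial in $\zeta$ with bounded operator
coefficients. For small $\zeta$, the form $q_\zeta$ is thus closed and
sectorial.

Every point $z$ of the circle $|z-\lambda|=1/2$ is at distance at least
$1/2$ from the spectrum of $H$. Hence
\[
 \|G(H-z)^{-1}\|\le1+2|z+C+1|\le4C+4 .
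\]
Choose $r\le1$ with $2Cr(4C+4)<1$. For $|\zeta|<r$ and $z$ on the
circle, the resolvent of $q_\zeta$ exists and is equal to
\[
 G^{-1/2}\bigl((H-z)G^{-1}+P(\zeta)\bigr)^{-1}G^{-1/2}.
\]
The middle inverse is given by a convergent Neumann series, so it is
holomorphic in $\zeta$. The Riesz projection of the circle is therefore
holomorphic in $\zeta$, and it has rank one, as it does at $\zeta=0$.
The corresponding eigenvalue is holomorphic and lies inside the circle.
\qed

\end{document}
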